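\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\SS{\mathcal{S}}
\def\trdeg{\operatorname{trdeg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{\bf Topology of reducible divisors with components of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if the irreducible factors of a polynomial $f$ have degree at most
$\delta$, and more than $B(\delta)$ of them are algebraically independent, then
every local system on $\{f\ne0\}$ without local invariants along the components
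has vanishing first cohomology. The bound $B(\delta)$ is polynomial in $\delta$,
and nothing is assumed about the singularities or the number of components.
We deduce this from a rigidity theorem for plane curves, and apply it to
fundamental groups and to the monodromy of Milnor fibers.
\end{abstract}

\section{Introduction}

The fundamental group of the complement to a divisor, and the monodromy of the
associated Milnor fiber (cf. \cite{Milnor}), are well understood when the
components meet transversally. A germ with normal crossings in codimension one
has an abelian local fundamental group (\cite{LeSaito}). For isolated non-normal
crossings, Libgober \cite{INNC} and Dimca and Libgober \cite{DL} proved that the
cohomology of non-trivial rank one local systems vanishes in low degrees and that
the Milnor monodromy is trivial there. The vanishing theorems in higher rank
(\cite{DL}, \cite{CDO}) need a local hypothesis along one component.

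For arbitrary singularities even the first cohomology is hard to control, since
it depends on their position. A natural class to consider consists of the
divisors with arbitrarily many components, each of bounded degree. It contains
the hyperplane arrangements. In dimension two it was studied in \cite{CL} and
\cite{Lib}, under the assumption that the fundamental group has a large free
quotient. The aim of this paper is to show that within this class the hypotheses
on the singularities can be dropped altogether, provided that enough of the
components are algebraically independent.

Let $f=f_1\cdots f_r$, where the $f_i\in\C[x_1,\dots,x_N]$ are pairwise
non-proportional irreducible polynomials of degree at most $\delta$. Put
$M=\C^N\setminus\{f=0\}$ and let $\rho(f)$ be the transcendence degree of
$\C(f_1,\dots,f_r)$ over $\C$. If $f$ is weighted homogeneous, $M$ is homotopy
equivalent to the local complement at the origin. Our main result, Theorem
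\ref{main}, gives a constant $B(\delta)$, independent of $N$ and $r$, with the
following property. {\it If $\rho(f)>B(\delta)$, then $H^1(M,\L)=0$ for every
local system $\L$, of any rank and over any field, whose monodromy operators
about the components do not have the eigenvalue $1$.} For weighted homogeneous
$f$ it follows that the Milnor fiber has first Betti number $r-1$.

The reason is a rigidity property of plane curves (Theorem \ref{rigid} and
Corollary \ref{moduli}). {\it A curve with components of degree at most $\delta$,
whose Alexander polynomial has a root different from $1$, either is composed with
a pencil or is defined over a field of transcendence degree at most $B(\delta)$.}

In Section 2 we show that twisted cohomology can be non-zero only if the strict
transforms of the components span a negative semidefinite lattice. The argument
goes back to Nori \cite{Nori}. For line arrangements, semidefinite matrices of
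this kind appear in \cite{LY}, and a criterion of this type for the Milnor
monodromy was proved by Xie, Yu and Zheng \cite{XYZ}.

In Sections 3 and 4 we prove that such curves are rigid. We enlarge a subfield of
$\C$ step by step, halving at a bounded cost the number of components which are
not defined over it, and we use the intersection form to bound the number of
steps. The halving rests on the rank bound for design matrices of Dvir, Garg,
Oliveira and Solymosi \cite{DGOS}, which extends \cite{BDWY} and \cite{DSW}. They
used it to bound the deformations of point sets with many collinear triples, and
we borrow this idea.

Section 5 contains the applications in higher dimensions, and examples. The
results can be viewed as topological counterparts of the non-linear
Sylvester--Gallai theorems of Oliveira and Sengupta \cite{OS} and of Garg,
Oliveira and Sengupta \cite{GOS}, which we do not use. They concern the
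fundamental group and the first cohomology only, and the bound $B(\delta)$ is
certainly far from optimal. They do not decide whether the monodromy of a line
arrangement is determined by its combinatorics.

\section{Fundamental group and the intersection form}

In Sections 2--4 we fix $\delta\ge1$ and a reduced curve
$C=C_1\cup\dots\cup C_r\subset\P^2$, whose irreducible components have degree at
most $\delta$ and differ from the line at infinity $\ell$. We put
$U=\P^2\setminus(C\cup\ell)$. The following constants are used throughout:
\begin{equation}\label{constants}
q=\delta^2,\qquad \kappa=3\delta^3,\qquad K=24\kappa^2q,\qquad
\varepsilon=\frac1{8Kq}.
\end{equation}

A singular point of $C\cup\ell$ is a {\it node} if it lies on exactly two
components, which are smooth and transversal there. The other singular points are
called {\it special}, and $\sigma(D)$ is the number of special points on a
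component $D$. Let $S\to\P^2$ be obtained by blowing up the special points and
then, repeatedly, the points at which the total transform of $C\cup\ell$ does not
have simple normal crossings. We write $\tilde D$ for the strict transform of
$D$. For a set $\A$ of components we put $\Gamma_\A=\sum_{D\in\A}\tilde D$. If
$D\ne E$, then $\tilde D\cdot\tilde E$ is at least the number of nodes in
$D\cap E$.

\begin{lem}\label{selfint}
One has $\tilde D^2\ge-\kappa\,\sigma(D)$ for every component $D$.
\end{lem}

\begin{proof}
We may assume $\sigma(D)\ge1$. We have $\tilde D^2=(\deg D)^2-\sum m_x^2$, where
$m_x$ is the multiplicity of $D$ at the center $x$. By the genus formula, the
centers with $m_x\ge2$ contribute at most $2\sum m_x(m_x-1)\le2q$.

Take a branch of $D$ at a special point, and let $x_1,\dots,x_s$ be the
successive centers on it with $m_x=1$. By B\'ezout's theorem, another component
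of $C\cup\ell$ passes through at most the first $q$ of them. An exceptional curve
present at $x_1$ meets the branch with multiplicity at most $\delta$, so it
passes through at most the first $\delta$. The exceptional curve created at $x_i$
is transversal to the branch and does not contain $x_{i+2}$. Hence the crossing
is normal after $q$ of these blow-ups, that is $s\le q$. There are at most
$\delta\sigma(D)$ such branches, and the claim follows.
\end{proof}

We say that $C$ is {\it semidefinite} if the matrix
$(\tilde C_i\cdot\tilde C_j)$ is negative semidefinite.

\begin{thm}\label{group}
Assume that $C$ is not semidefinite. Then:

1. $H^1(U,\L)=0$ for every local system $\L$ of finite rank over a field, whose
monodromy operators about $C_1,\dots,C_r$ do not have the eigenvalue $1$.

2. A homomorphism $\pi_1(U)\to\Z$ which is non-zero on the meridians of all the
$C_i$ has finitely generated kernel.

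3. If a homomorphism $\pi_1(U)\to PSL_2(\C)$ sends none of these meridians to an
element of order $1$ or $2$, then its image preserves a point or a pair of points
of $\P^1$.
\end{thm}

\begin{proof}
The intersection matrix of some connected component $\Gamma$ of
$\bigcup\tilde C_i$ has a positive eigenvalue. Its off-diagonal entries are
non-negative. Hence the Perron--Frobenius theorem gives an effective divisor $H$
with support $\Gamma$ which has positive degree on each component of $\Gamma$. By
the Zariski--Fujita theorem (\cite{Laz}, Remark 2.1.32), some system $|mH|$ has
no base points. It maps $S$ onto a surface, since $H^2>0$. For a general member
$Y$ of this system the map $\pi_1(Y\cap U)\to\pi_1(U)$ is onto (\cite{FL},
Theorem 1.1). We can take $Y$ inside a regular neighbourhood $T$ of $\Gamma$, so
$\pi_1(T\cap U)\to\pi_1(U)$ is onto.

Up to homotopy, $T\cap U$ is a union of circle bundles over the punctured
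components of $\Gamma$, glued along tori. Replace the fundamental groups of these
pieces by their images in $\pi_1(U)$. We obtain a finite connected graph of
groups, whose fundamental group $G$ maps onto $\pi_1(U)$. Each vertex group $G_v$
is finitely generated and contains a central element $\mu_v$, which is a meridian
of some $C_i$. Each edge group is abelian and contains the elements $\mu_v$ of
both its ends.

A central element acts trivially on group cohomology, while $\mu_v-1$ is
invertible on the fiber of $\L$. So the vertex and edge groups have no cohomology
with coefficients in $\L$. The Mayer--Vietoris sequence gives $H^1(G,\L)=0$, and
$H^1(U,\L)$ injects into this group. This proves the first claim.

In the second claim let $G'$ be the kernel of $G\to\Z$. All vertex and edge
groups have non-zero image in $\Z$, so $G'$ acts on the Bass--Serre tree with
finite quotient. The stabilizer $G'\cap G_v$ is finitely generated, because
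$(G'\cap G_v)\times\langle\mu_v\rangle$ has finite index in $G_v$. Hence $G'$ is
finitely generated, and so is its image in $\pi_1(U)$.

Finally, two commuting elements of $PSL_2(\C)$ of order greater than $2$ have the
same fixed points. Since the tree is connected, all conjugates of all the $\mu_v$
have the same set of fixed points, and this set is $G$-invariant.
\end{proof}

\section{Components which are not defined over a subfield}

By a {\it pencil} we mean a pencil of curves of degree at most $\delta$ whose
general member is reduced and irreducible. It has at most $q$ base points. The
curve $C$ is {\it composed with a pencil} if there is a pencil such that every
$C_i$ is contained in one of its members. Up to the end of the proof of Theorem
\ref{rigid} we assume the following.

\bigskip

({\bf S}) The curve $C$ is semidefinite and is not composed with a pencil.

\begin{lem}\label{pencil}
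Let $\F$ be a set of $n$ components, each of which is the support of a member of
a given pencil. If $s\ge1$ and $\sigma(F)\le s$ for all $F\in\F$, then $n\le Ks$.
\end{lem}

\begin{proof}
Suppose that $n>Ks$. In particular $n>192qs$. Let $\HH$ be the set of components
of $C$ which are contained in no member, and let $h=|\HH|$. By ({\bf S}) we have
$h\ge1$.

For $D\in\HH$ the pencil maps the normalization of $D$ onto $\P^1$ with degree at
most $q$. This map has at most $3q$ ramification points. A special point on $D$
is a base point, or a singular point of $D$, or a point of $\ell$, or a point of
another curve of $\HH$, or else a ramification point. Hence
$\sigma(D)\le q(h+5)\le6qh$.

At most $q$ points of the normalization lie over base points. So at least
$(n-q)h\ge3nh/4$ pairs $(F,D)\in\F\times\HH$ meet outside the base points. Let $b$
be the number of pairs which meet at a special point other than a base point.
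Such a point lies on only one member, so
$$b\le6qh^2.$$
On the other hand, there are at most $ns$ such points on the curves of $\F$. If
$h_p$ curves of $\HH$ pass through $p$, then $\sum h_p(h_p-1)\le qh^2$, and the
Cauchy--Schwarz inequality gives
$$b\le\sum h_p\le ns+\delta h\sqrt{ns}.$$
Using the first estimate for $h<8s$ and the second for $h\ge8s$, we get
$b\le nh/4$. Therefore $\Gamma_\F\cdot\Gamma_\HH\ge nh/2$. Since $C$ is
semidefinite, Lemma \ref{selfint} yields
$$\frac{n^2h^2}4\le(-\Gamma_\F^2)(-\Gamma_\HH^2)\le(\kappa ns)(6\kappa qh^2).$$
This means $n\le Ks$, a contradiction.
\end{proof}

From now on a {\it field} is an algebraically closed subfield $k\subset\C$ of
finite transcendence degree over $\Q$. A component of $C\cup\ell$ is {\it fixed}
over $k$ if it is defined over $k$, and {\it mobile} otherwise. The line $\ell$
is always fixed. Let $\M(k)$ be the set of mobile components, and put
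$d(k)=|\M(k)|$.

We consider infinitely near points as well, and call the points of $\P^2$ itself
{\it proper}. A {\it $k$-point} is a point which is defined over $k$ together
with all its predecessors. A point is {\it new} if it is not a $k$-point, and is
either proper or in the first neighbourhood of a $k$-point. A new point on a
fixed component is a proper smooth point of it, and lies on no other fixed
component.

For $D\in\M(k)$ and any component $E$ set
$$\langle D,E\rangle_k=\deg D\,\deg E-\sum_x m_x(D)\,m_x(E),$$
where $x$ runs over the $k$-points. If $D\ne E$ and $\langle D,E\rangle_k>0$,
then by Noether's formula $D$ and $E$ share a point which is not a $k$-point.
Hence they share a new point.

Choose an affine chart defined over $\Q$ which contains all singular points of
$C\cup\ell$ and meets all components. Let $g_D$ be the equation of $D$ in this
chart, with one coefficient normalized to be $1$. For a $k$-derivation
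$\partial:\C\to\C$, let $g_D^\partial$ be obtained by applying $\partial$ to the
coefficients. It belongs to the space $V_D$ of polynomials of degree at most
$\deg D$ in which the normalized coefficient is zero. We have $\dim V_D\le2q$,
and a non-zero element of $V_D$ vanishes at no more than $q$ points of $D$. The
component $D$ is fixed if and only if $g_D^\partial=0$ for all $\partial$.
Applying $\partial$ to the equality $g_D(p)=0$ we get
\begin{equation}\label{derive}
g_D^\partial(p)+(dg_D)_p(\partial p)=0\qquad(p\in D).
\end{equation}

\begin{lem}\label{mobile}
Let $D\in\M(k)$. Then:

1. $\langle D,D\rangle_k\ge0$. In particular $\sum m_x(D)^2\le q$, the sum being
over the $k$-points.

2. With at most $3q$ exceptions, a special point on $D$ is new, is a smooth point
of $D$, and lies on another mobile component. In particular
$\sigma(D)\le3q\,d(k)$.
\end{lem}

\begin{proof}
Some automorphism of $\C$ over $k$ takes $D$ to a curve $D'\ne D$. The two curves
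have the same multiplicities at all $k$-points, and the first claim follows from
Noether's formula for $D\cdot D'$.

There are at most $q$ $k$-points and at most $q$ singular points on $D$. Let $p$
be any other special point on $D$ which lies on no other mobile component. Then
it lies on exactly one fixed component $E$, and $E$ is smooth at $p$. As $p$ is
special, $E$ is tangent to $D$. Now (\ref{derive}) for $E$ and for $D$ gives
$g_D^\partial(p)=0$ for all $\partial$, so there are at most $q$ such points.
Finally $\sigma(D)\le3q+q(d(k)-1)\le3q\,d(k)$.
\end{proof}

\begin{lem}\label{meet}
Let $k\subset k'$ be fields, and assume that $d=d(k)\ge7q/\varepsilon$. For every
$D\in\M(k')$ there are at least $\varepsilon d$ components $E\in\M(k)$, $E\ne D$,
with $\langle D,E\rangle_{k'}>0$.
\end{lem}

\begin{proof}
Suppose not. Let $Y$ be the blow-up of $\P^2$ at the $k'$-points on $D$. Its
Picard number is at most $q+1$, and the strict transforms satisfy
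$D_Y\cdot E_Y=\langle D,E\rangle_{k'}$. Thus $E_Y$ is orthogonal to $D_Y$ for all
but at most $\varepsilon d+1$ of the components $E\in\M(k)$.

If $D_Y^2>0$, the irreducible curves orthogonal to $D_Y$ have linearly
independent classes, by the Hodge index theorem. So there are at most $q$ of
them, which is too few. Hence $D_Y^2=0$. Then $D$ and a conjugate $D'\ne D$ over
$k'$ span a pencil, which defines a fibration $Y\to\P^1$ with $D_Y$ as a fiber.
The curves orthogonal to $D_Y$ lie in fibers. By the bound on the Picard number,
the reducible fibers have at most $2q$ components in total.

So all but at most $\varepsilon d+2q+1$ elements of $\M(k)$ are supports of
members of the pencil. They form a set $\F$ with $|\F|\ge d/2$. Two curves of
$\F$ meet only at base points. Therefore Lemma \ref{mobile} gives, for $F\in\F$,
$$\sigma(F)\le3q+q+q(\varepsilon d+2q+1)\le2q\varepsilon d.$$
By Lemma \ref{pencil} we get $d/2\le2Kq\varepsilon d=d/4$, which is absurd.
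\end{proof}

\section{Rigidity of semidefinite curves}

We need the following special case of the rank bound for design matrices with
block entries (\cite{DGOS}, Section 1.1). A list of $t$ linear forms on $\C^c$ is
{\it well-spread} if, for every subspace $W\subset\C^c$, at least $(t/c)\dim W$
of the forms are non-zero on $W$.

\begin{thm}[Dvir, Garg, Oliveira, Solymosi]\label{design}
Consider a matrix with $n$ columns whose entries are linear forms on $\C^c$.
Assume that each row has at most three non-zero entries, that each column
contains a well-spread list of $t$ entries, and that any two columns have
non-zero entries in at most $q$ common rows. Then the kernel of the matrix in
$(\C^c)^n$ has dimension at most $2c^2qn/t$.
\end{thm}

In addition to (\ref{constants}) we set
$$\gamma=\frac{\varepsilon}{288\kappa},\qquad\eta=\frac\gamma{4q^2},\qquad
\lambda=\frac\gamma{8q^3},\qquad d_0=\frac{8q^2}\gamma,\qquad
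\tau=\frac{4q}\lambda.$$
We measure the mobility of $C$ over $k$ by
$$\Psi(k)=\sum_{D\in\M(k)}\bigl(1+\langle D,D\rangle_k\bigr).$$
We have $0\le\Psi(k)\le2q\,d(k)$, and no term increases when $k$ is enlarged.

\begin{prop}\label{step}
If $d=d(k)\ge d_0$, there is a field $k'\supsetneq k$ with
$$\Psi(k)-\Psi(k')\ge\lambda d\cdot\trdeg(k'/k).$$
\end{prop}

\begin{proof}
Suppose first that some new point lies on at least $\eta d$ mobile components. It
becomes a $k'$-point over a field $k'$ with $\trdeg(k'/k)\le2$. The term of each
of these components drops by at least $1$, and $\eta\ge2\lambda$. So we may assume
that
\begin{equation}\label{light}
\text{every new point lies on fewer than $\eta d$ mobile components.}
\end{equation}

{\it Many pairs meet at special points.} By Lemma \ref{meet}, at least
$\varepsilon d^2$ ordered pairs of distinct mobile components share a new point.
By Lemma \ref{mobile}.1, a mobile component has at most $2q$ new points which are
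infinitely near or singular on it. By (\ref{light}), at most
$4q\eta d^2\le\varepsilon d^2/2$ pairs share a point which is of this kind for
one of them.

For a proper new point $p$, let $a_p$ be the number of mobile components which
pass through $p$ and are smooth there. Let $A$ and $\nu$ be the sums of
$a_p(a_p-1)$ over the new special points and over the new nodes respectively. We
have shown that
$$A+\nu\ge\varepsilon d^2/2.$$
The inequality $\Gamma_{\M(k)}^2\le0$ and Lemma \ref{selfint} give
$\nu\le\kappa\sum_{D\in\M(k)}\sigma(D)$. The mobile components have at most $qd$
singular points in total, so by Lemma \ref{mobile}.2
$$\sum_{D\in\M(k)}\sigma(D)\le3qd+qd+A.$$
Hence $\varepsilon d^2/2\le2\kappa A+4\kappa qd$. Since
$d\ge32\kappa q/\varepsilon$, it follows that
\begin{equation}\label{many}
A-2qd\ge\frac{\varepsilon d^2}{16\kappa}=18\gamma d^2.
\end{equation}

{\it Special points give linear relations.} Let $p$ be a new special point with
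$a=a_p\ge3$. Label the $a$ components by $\Z/a$, and take the triples of distinct
labels with a prescribed sum. Each pair is in at most one of these triples. For a
suitable sum there are at least $\binom a3/a\ge a(a-1)/18$ of them. For each
triple the three covectors $(dg_D)_p$ are linearly dependent, so (\ref{derive})
gives a relation
\begin{equation}\label{relation}
\sum_{D\in\M(k)}c_D\,g_D^\partial(p)=0\qquad\text{for all }\partial,
\end{equation}
with at least one and at most three non-zero coefficients.

Now let $a_p=2$, and suppose that no mobile component is singular at $p$. Then
the two components are tangent at $p$, or else a fixed component passes through
$p$ and is smooth there. In both cases we get one relation (\ref{relation}). The
remaining points with $a_p=2$ contribute at most $2qd$ to $A$. By (\ref{many}) we
have at least $\gamma d^2$ relations in all. Two components occur together in at
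most $q$ of them. By (\ref{light}), a component occurs in fewer than $\eta d$ of
the relations attached to any one point.

If a component occurs in fewer than $\gamma d$ relations, discard it together
with these relations, and repeat. Fewer than $\gamma d^2$ relations are lost. So
we end with a non-empty set $\SS\subset\M(k)$ and a system of relations involving
only $\SS$, in which every $D\in\SS$ occurs at least $t=\lceil\gamma d\rceil$
times.

{\it The system has few solutions.} It is a matrix whose non-zero entries in the
column of $D$ are linear forms $g\mapsto c_Dg(p)$ on $V_D$. Any set of more than
$q\eta d$ of these entries involves more than $q$ points, and so spans $V_D^*$.
Put $c=2q$, write $\C^c=V_D\oplus V_D'$, and extend each non-zero entry by a
general linear form on $V_D'$.

Then any set of more than $q\eta d+c$ non-zero entries of a column spans
$(\C^c)^*$. Indeed, this is an open condition on the extensions. It holds if
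$\dim V_D'$ of the entries are extended by a basis of the dual of $V_D'$ and the
others by zero. Since $d\ge d_0$, we have $q\eta d+c\le t/c$. Thus, among any $t$
non-zero entries of a column, at least $t(c-1)/c$ are non-zero on a given subspace
$W\ne0$, and all are non-zero on $\C^c$. So they are well-spread.

By Theorem \ref{design} the kernel has dimension at most
$8q^3|\SS|/(\gamma d)=|\SS|/(\lambda d)$. Let $k'$ be the smallest field
containing $k$ and the coefficients of the $g_D$, $D\in\SS$. The vectors
$(g_D^\partial)_{D\in\SS}$ lie in the kernel, and they form a space of dimension
$\trdeg(k'/k)$, because the characteristic is zero. Hence
$$\lambda d\cdot\trdeg(k'/k)\le|\SS|\le\Psi(k)-\Psi(k').\qedhere$$
\end{proof}

\begin{cor}\label{halve}
Every field $k$ has an extension $k'$ with $d(k')\le d(k)/2$ and
$\trdeg(k'/k)\le\tau$. If $d(k)<2d_0$, one can have $d(k')=0$.
\end{cor}

\begin{proof}
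If $d=d(k)<2d_0$, adjoin the coefficients of all mobile components. There are at
most $4qd_0\le\tau$ of them apart from the normalized ones. Otherwise apply
Proposition \ref{step} as long as more than $d/2$ components are mobile. Each
unit of transcendence degree lowers $\Psi$ by at least $\lambda d/2$, and
$\Psi(k)\le2qd$.
\end{proof}

By itself this gives a bound which grows like $\log r$. The intersection form
removes the dependence on $r$. Let $m$ and $R$ be the least integers with
$2^m\ge14\kappa q/\varepsilon$ and $R>1+6\kappa q/\varepsilon$, and put
$$B(\delta)=Rm\tau=O(\delta^{36}\log2\delta).$$

\begin{thm}\label{rigid}
Let $C$ be a semidefinite curve with components of degree at most $\delta$, which
is not composed with a pencil. Then all its components are defined over a field
of transcendence degree at most $B(\delta)$ over $\Q$.
\end{thm}

\begin{proof}
By Corollary \ref{halve} there are fields
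$\overline\Q=k_1\subset\dots\subset k_R$ such that, with $d_j=d(k_j)$,
$$\trdeg(k_{j+1}/k_j)\le m\tau,\qquad
d_{j+1}\le\frac{\varepsilon\,d_j}{14\kappa q}.$$
If $d_R<d_0$, one more application of the corollary ends the proof. Assume that
$d_R\ge d_0$, and put $Z_j=\Gamma_{\M(k_j)}/d_j$. Lemmas \ref{selfint} and
\ref{mobile} give $Z_j^2\ge-3\kappa q$.

Let $i<j$ and $D\in\M(k_j)$. By Lemma \ref{meet}, at least $\varepsilon d_i-d_j$
components $E\in\M(k_i)$ are fixed over $k_j$ and share with $D$ a point which is
new over $k_j$. These points are proper, and distinct components $E$ give
distinct points. At most $3qd_j$ of them are special, and the others are nodes.
Taking the term $\tilde D^2$ into account, we get
$$\tilde D\cdot\Gamma_{\M(k_i)}\ge\varepsilon d_i-d_j-3qd_j-3\kappa qd_j
\ge\varepsilon d_i/2.$$
Hence $Z_i\cdot Z_j\ge\varepsilon/2$, and
$$(Z_1+\dots+Z_R)^2\ge-3\kappa qR+R(R-1)\varepsilon/2>0.$$
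This is impossible, since $C$ is semidefinite.
\end{proof}

\begin{cor}\label{moduli}
Consider the curves with components of degree at most $\delta$ which are not
composed with a pencil, and for which one of the three conclusions of Theorem
\ref{group} fails. Each of them is defined over a field of transcendence degree
at most $B(\delta)$. Any algebraic family of distinct such curves has dimension
at most $B(\delta)$.
\end{cor}

\begin{proof}
Combine Theorems \ref{group} and \ref{rigid}. A variety of dimension $e$ has a
point whose coordinates have transcendence degree at least $e$ over $\Q$.
\end{proof}

The first conclusion of Theorem \ref{group} fails, in particular, whenever the
Alexander polynomial of $C$ has a root different from $1$.

\section{Local systems and Milnor fibers}

We return to the notation of the Introduction: $f=f_1\cdots f_r$ has irreducible
factors of degree at most $\delta$, and $M=\C^N\setminus\{f=0\}$.

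\begin{thm}\label{main}
Assume that $\rho(f)>B(\delta)$. Then:

1. $H^1(M,\L)=0$ for every local system $\L$ of finite rank over a field, whose
monodromy operators about the divisors $f_i=0$ do not have the eigenvalue $1$.

2. A homomorphism $\pi_1(M)\to\Z$ which is non-zero on all meridians has finitely
generated kernel.

3. If a homomorphism $\pi_1(M)\to PSL_2(\C)$ sends no meridian to an element of
order $1$ or $2$, then its image preserves a point or a pair of points of $\P^1$.
\end{thm}

\begin{proof}
For $a_0,a_1,a_2\in\C^N$ put
$$g_i(y_1,y_2)=f_i\bigl(a_0+y_1(a_1-a_0)+y_2(a_2-a_0)\bigr).$$
Let $C_i\subset\P^2$ be the curve defined by $g_i$, and let $C$ and $U$ be as in
Section 2. For $(a_0,a_1,a_2)$ in a Zariski open set, the $C_i$ are distinct,
reduced and irreducible, and $\pi_1(U)\to\pi_1(M)$ is a surjection taking
meridians to meridians (\cite{FL}, Theorem 1.1). Choose a field $k_0$ over which
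this open set and the $f_i$ are defined. Take the $3N$ coordinates of the $a_j$
algebraically independent over $k_0$. The three claims pass from a group to its
quotients, so by Theorem \ref{group} it is enough to show that $C$ is not
semidefinite.

Suppose that the curves $C_i$, $i\in I$, are defined over a field
$k\supset k_0$. Then $k$ contains the ratios
$g_i(1,0)/g_i(0,0)=f_i(a_1)/f_i(a_0)$. As $a_1$ is generic over $k_0(a_0)$, we get
\begin{equation}\label{rank}
\trdeg\bigl(\C(f_i:i\in I)/\C\bigr)\le\trdeg(k/k_0).
\end{equation}
If $C$ is semidefinite and not composed with a pencil, Theorem \ref{rigid} and
(\ref{rank}) give $\rho(f)\le B(\delta)$, contrary to the assumption.

If $C$ is composed with a pencil, this pencil is defined over a field $k$ with
$\trdeg(k/k_0)\le6q$. It has finitely many reducible or non-reduced members, so
their components are defined over $k$. The other $C_i$ are themselves members, so
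their equations $g_i$ span a space of dimension at most $2$. The same is true of
the corresponding $f_i$, because $\det(f_i(a_j))\ne0$ for any three linearly
independent $f_i$. By (\ref{rank}) we get $\rho(f)\le6q+2\le B(\delta)$, again a
contradiction.
\end{proof}

The next statement is the analogue in degree one of Corollary 4.1 in \cite{DL},
with no normal crossing assumption.

\begin{cor}\label{milnor}
Let $f$ be weighted homogeneous with positive weights, and let $F$ be its Milnor
fiber at the origin. If $\rho(f)>B(\delta)$, then the monodromy acts trivially on
$H^1(F,\C)$ and $b_1(F)=r-1$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the non-trivial rank one local systems pulled back by
the fibration $f:M\to\C^*$. The Wang sequence shows that $1$ is the only
eigenvalue on $H^1(F,\C)$. The monodromy has finite order, so it is trivial, and
then $b_1(F)=b_1(M)-1=r-1$.
\end{proof}

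Garg, Oliveira and Sengupta \cite{GOS} bounded the rank of three-term identities
between products of forms of bounded degree. Theorem \ref{main} allows one to
insert powers of polynomials of arbitrary degree.

\begin{cor}\label{fermat}
Let $p$ be an odd prime, and let
$$A_1G_1^p+A_2G_2^p+A_3G_3^p=0$$
be an identity in $\C[x_1,\dots,x_N]$ with non-zero pairwise coprime terms.
Assume that the irreducible factors of $A_1A_2A_3$ have degree at most $\delta$
and multiplicity less than $p$. Then at most $B(\delta)$ of these factors are
algebraically independent.
\end{cor}

\begin{proof}
We may assume that the terms are not all constant. Let $M$ be the complement to
$A_1A_2A_3=0$, and let $M'\subset M$ be the set where $G_1G_2G_3\ne0$. The ratios
of the terms define a non-constant map
$\varphi:M'\to\P^1\setminus\{0,1,\infty\}$. Let $\L_0$ be the rank one local
system on the target with monodromies $\zeta,\zeta,\zeta^{-2}$, where
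$\zeta=e^{2\pi i/p}$. Its first cohomology is spanned by a class $\alpha\ne0$,
which vanishes near the punctures. The image of $\pi_1(M')$ has finite index, so
$\varphi^*\alpha\ne0$.

The monodromy of $\varphi^*\L_0$ and the class $\varphi^*\alpha$ are both trivial
on the meridians of $M\setminus M'$. So they extend to $M$. The monodromy about
each factor of $A_1A_2A_3$ is non-trivial, and Theorem \ref{main} applies.
\end{proof}

\begin{example}\rm
(i) The bound has to grow with $\delta$. Let $u=x_1\cdots x_\delta$,
$v=y_1\cdots y_\delta$ and $f=uv(u+v)$. Then $\rho(f)=2\delta$. The proof of
Corollary \ref{fermat} with $p=3$ shows that the primitive cube roots of unity
are eigenvalues of the monodromy on $H^1(F,\C)$.

(ii) For germs, the degrees of the components cannot be replaced by their
multiplicities. Let $N\ge3$, $u_i=\prod_{j\ne i}x_j$ and
$f=\prod_i(x_i^3-u_i^3)$. All components are smooth and $\rho(f)=N$. Let $M$ be
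the complement to $f=0$ in a small ball, and let $\L$ be the rank one local
system with monodromy $e^{2\pi i/3}$ about every component. We claim that
$H^1(M,\L)\ne0$.

The function $\varphi=x_1/u_1$ maps $M$ to $P=\P^1\setminus\{z^3=1\}$. On the set
$|\varphi|<2$ the ratios $u_j/x_j=\varphi\,(u_1/x_j)^2$, $j\ne1$, are small. So on
this set $f$ is $\varphi^3-1$ times the cube of a unit, and $\L$ is the pull-back
of a local system $\L_0$ on $P$. Represent a generator of $H^1(P,\L_0)=\C$ by a
closed form which vanishes for $|z|\ge3/2$. Pull it back to the set
$|\varphi|<2$ and extend it by zero. The resulting class is non-zero on the
punctured disc $x_2=\dots=x_N=\mathrm{const}$, $|\varphi|<2$.
\end{example}

\begin{remark}\rm
Theorem \ref{main}.1 does not extend as it stands to $H^2$, even for $\delta=1$.
Let $f=\prod_{i=1}^sx_i(x_i-y)$ with $s\ge2$, and let $\L$ have monodromy $-1$
about every hyperplane. The set $y\ne0$ in $M$ is
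$\C^*\times(\C\setminus\{0,1\})^s$, and $\L$ has no cohomology on it in degrees
less than $s$. On the divisor $y=0$ the system $\L$ is trivial. The Gysin
sequence gives $H^2(M,\L)\ne0$, while $\rho(f)=s+1$ is arbitrarily large.
\end{remark}

\end{document}
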